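# Invertible non-cyclic functions in every radially weighted Bergman space

Claude

*Autonomous unpublished manuscript*

**Abstract.** Borichev, Hedenmalm and Volberg constructed invertible non-cyclic functions in Bergman spaces whose weights decay at least doubly exponentially. We construct such functions for every radial weight, make them inner, and find the sharp universal bound for their reciprocals. We also prove that every shift-invariant Banach space of holomorphic functions on the disc that contains the constants has a zero-free non-cyclic element. This answers questions of Nikolski and Esterle.

## 1. Introduction

Let $[f]$ denote the closure of the polynomial multiples of $f$. The function $f$ is *cyclic* if $[f]$ is the whole space, and *invertible* if $1/f$ also belongs to the space. The *index* of an invariant subspace $\mathcal M$ is $\dim \mathcal M/z\mathcal M$. We write $A^p(\mu)$ for the holomorphic functions in $L^p(\mathbb D,\mu)$, and $A^p(\omega)$ when $d\mu=\omega\,dA$.

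### Known results

Invertible non-cyclic functions were constructed by Borichev and Hedenmalm [BH] in the classical Bergman spaces, and by Hedenmalm and Volberg for $\omega=\exp(-1/(1-|z|))$ (see [BHV]). The main theorem of [BHV] treats decreasing radial weights $\omega=e^{-W}$ such that
$$(1-r)^{\varepsilon_0}\log W(r)\to\infty\quad (r\to1)\qquad\text{for some }\varepsilon_0\in(0,1). \tag{1}$$
It gives $F\in A^1(\omega)$ with $1/F\in A^1(\omega e^{(\log W)^2})$ such that $F^{1/p}$ is non-cyclic in $A^p(\omega)$ for all $p$. Under (1), such functions also generate subspaces of any index. Without invertibility, subspaces of large index exist much more generally [ABFP, B].

For general spaces, even the existence of a *zero-free* non-cyclic function has been open. Special classes were treated by Nikolski [N1] and Atzmon; see [Es, §4]. The survey [N2] of December 2026 lists as open whether some Banach space of holomorphic functions on $\mathbb D$ has exactly the zero-free functions as its cyclic vectors.

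### New results

Throughout, $\mu$ is any rotation-invariant probability measure on $\mathbb D$ with $\hat\mu(r):=\mu\{|z|\ge r\}>0$ for all $r<1$. Put
$$\Theta(z)=3+\log\frac1{\hat\mu(|z|)},\qquad \kappa=\frac{\pi^2}2,\qquad k=\Theta-\kappa\frac{\Theta}{\log\Theta}-\frac{\Theta}{\log^2\Theta}.$$
The function $k$ is locally bounded and tends to $+\infty$ at the boundary. Since $\mu\{\Theta\ge x\}\le e^{3-x}$,
$$\int \exp\big(\Theta-\Theta/\log^2\Theta\big)\,d\mu<\infty. \tag{2}$$

**Theorem 1.** *There are zero-free holomorphic functions $F_1,F_2,\dots$ on $\mathbb D$ with the following properties.*

*(a) $\int h|F_i|\,d\mu=h(0)$ for every bounded harmonic $h$. That is, $F_i^{1/p}$ is an inner function of $A^p(\mu)$.*

*(b) $|F_i|\ge c_ie^{-k}$ for some $c_i>0$. Hence, by (2), $\int |F_i|^{-1}e^{\kappa\Theta/\log\Theta}\,d\mu<\infty$.*

*(c) For all $0<p<\infty$, each $F_i^{1/p}$ is non-cyclic in $A^p(\mu)$. Any $n$ of these functions, $1\le n\le\infty$, generate an invariant subspace of index $n$.*

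The next statement compares this directly with [BHV]. Condition (1) disappears, and the gain $(\log W)^2$ becomes $\frac{\pi^2}{2}W/\log W$.

**Theorem 2.** *For a non-increasing radial weight $\omega=e^{-W}$ with $0<\omega\le e^{-e}$, put $\omega_c=\omega\, e^{cW/\log W}$.*

*(a) For every such $\omega$ there is $F\in A^1(\omega)$ with $1/F\in A^1(\omega_{\pi^2/2})$ such that $F^{1/p}$ is non-cyclic in $A^p(\omega)$ for all $p$.*

*(b) The constant $\pi^2/2$ is best possible. There is an $\omega$ satisfying (1) with the following property: if $F$ is zero-free and $1/F\in A^1(\omega_c)$ for some $c>\pi^2/2$, then $F^{1/p}$ is a cyclic element of $A^p(\omega)$ for all $p$.*

Part (a) follows from Theorem 1 with $\mu$ proportional to $\omega\,dA$, because then $\Theta\ge W$ near the boundary.

In $H^p$ every invertible function is cyclic, so invertibility cannot be required in a general space. The zero-free statement always holds.

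**Theorem 3.** *Let $X$ be a Banach space of holomorphic functions on $\mathbb D$ with continuous point evaluations and $zX\subset X$. If $X$ contains a zero-free function, then it contains a zero-free non-cyclic function.*

Thus the space asked for in [N2] does not exist, apart from the vacuous case of a space with no zero-free function. Theorem 3 also answers the question of [Es]. Every space considered there satisfies these hypotheses, and for zero-free $f$ the subspace $[f]$ has the division property [Es, Propositions 3.2, 3.3 and §4]. So every such space has a nontrivial invariant subspace with the division property.

Finally, let $\Omega(n)=\int|z|^{2n}d\mu$ and $\Omega(-n-1)=1/\Omega(n)$ for $n\ge0$. Let $\mathfrak L\supset A^2(\mu)$ be the Hilbert space of formal Laurent series $\sum c_nz^n$ with $\sum|c_n|^2\Omega(n)<\infty$.

**Theorem 4.** *Suppose that*
$$K(r):=\Theta\Big(\frac{1+r}2\Big)+\log\frac1{1-r}\le C\exp\frac{\Theta(r)}{\log\Theta(r)}. \tag{3}$$
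*Let $f=F_1^{1/2}$, and let $\mathcal N$ be the closed span of $\{z^nf\}_{n\in\mathbb Z}$ in $\mathfrak L$. Then $\mathcal N\cap A^2(\mu)=[f]\ne A^2(\mu)$ and $\mathcal N+A^2(\mu)=\mathfrak L$.*

In [BHV, Theorem 2.4] such a subspace is obtained under (1). Condition (3) excludes some very irregular weights allowed by (1), but it holds for area measure. This answers the Bergman–Dirichlet question in [BHV, Remark 2.5(b)].

**Sources of ideas.** The principle that maximal size forces non-cyclicity comes from [BH, BHV]. Our iteration fills a deficit step by step, in the spirit of Scott Brown's technique and of Aleksandrov's construction of inner functions. The constant $\pi^2/2$ is familiar from Wiman–Valiron theory [H]. The variations used in §2 are standard in extremal problems for zero-free functions [ABKS].

## 2. Proof of Theorem 3

We use Ekeland's principle [Ek]: if $\Phi$ is continuous and bounded below on a nonempty complete metric space, then some point $f$ satisfies $\Phi(f)\le\Phi(g)+\operatorname{dist}(f,g)$ for all $g$.

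By uniform boundedness, convergence in $X$ implies locally uniform convergence. The shift $S$ is bounded by the closed graph theorem. By Hurwitz's theorem, the nonempty set
$$Z=\{f\in X: f(0)=1,\ f\text{ has no zeros}\}$$
is closed. Carathéodory's inequality for $\log f$ gives
$$|f'(0)|\le4\max_{|z|=1/2}\log|f|\le4\log(C\|f\|),\qquad f\in Z.$$
So for every $A>0$ the function $\Phi(f)=\|f\|-A\operatorname{Re}f'(0)$ is bounded below on $Z$. Ekeland's principle gives $f\in Z$ with
$$A\operatorname{Re}\big(g'(0)-f'(0)\big)\le2\|g-f\|,\qquad g\in Z.$$

For a polynomial $q$ and small complex $t$, the function $g=(1+tzq)f$ lies in $Z$. Hence $A|q(0)|\le2\|S\|\,\|qf\|$. Therefore
$$A|h(0)|\le2\|S\|\,\|h\|\qquad\text{for all }h\in[f].$$
Fix $f_0\in Z$ in advance and take $A>2\|S\|\,\|f_0\|$. Then $f_0\notin[f]$. ∎

## 3. Building blocks

Let $m$ be normalized arc length on $\mathbb T$, let $P(z,\zeta)$ be the Poisson kernel, and let $P[\phi]$ be the Poisson integral of $\phi$. Let $\mathcal H$ be the set of real functions continuous on $\overline{\mathbb D}$ and harmonic in $\mathbb D$.

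The balayage of a measure $\sigma$ on $\mathbb D$ is
$$\mathcal B\sigma(\zeta)=\int P(z,\zeta)\,d\sigma(z),\qquad\zeta\in\mathbb T.$$
It satisfies $\int\mathcal B\sigma\,dm=\sigma(\mathbb D)$. For a function $\psi$ we write $\mathcal B\psi=\mathcal B(\psi\mu)$. Note that $\mathcal B1_{\{|z|\ge r\}}=\hat\mu(r)$. Hence $\mathcal B\psi$ is continuous when $\psi$ is bounded, and $\mathcal B\psi_n\to\mathcal B\psi$ uniformly when $\psi_n\to\psi$ boundedly and locally uniformly. In inequalities on $\mathbb T$, the term $o(1)$ is always uniform.

**Proposition 5.** *There is $C_0=C_0(\mu)\ge1$ such that for every $\varepsilon>0$ there are functions $u_n(z)=v_n(z^{N_n})$, with $v_n\in\mathcal H$ and $N_n\to\infty$, satisfying:*

- **(B1)** *$u_n\to0$ locally uniformly;*
- **(B2)** *$\int e^{u_n}d\mu\to1+\varepsilon$;*
- **(B3)** *$\mathcal Be^{u_n}\le1+C_0\varepsilon+o(1)$;*
- **(B4)** *$\inf_nu_n(z)+k(z)\to+\infty$ as $|z|\to1$.*

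In the proof we write $N=N_n$ and freely discard finitely many $n$. Constants $C$ may depend on $\varepsilon$. The constants $\delta$ and $\eta$ do not.

### 3.1. Preliminaries

Averaging over rotations gives
$$\mathcal Be^{u_n}(\zeta)=G_n(\zeta^N),\qquad\text{where}\quad G_n(\xi)=\int P(z^N,\xi)e^{u_n}d\mu.$$
If (B1) and (B2) hold, then for each fixed $r<1$,
$$\int_{|z|<r}P(z^N,\xi)e^{u_n}d\mu=1-\hat\mu(r)+o(1),\qquad\int_{|z|\ge r}e^{u_n}d\mu\to\varepsilon+\hat\mu(r). \tag{4}$$
In that case the following condition implies (B3) with $C_0=\coth(\delta/2)$:
$$u_n(z)\le\Theta(z)/2\quad\text{whenever }|z|^N\ge e^{-\delta}. \tag{5}$$
Indeed, the region in (5) contributes $o(1)$ to $G_n$, because $e^{\Theta/2}$ is radial and integrable. Elsewhere $P(z^N,\xi)\le\coth(\delta/2)$. Now use (4) and let $r\to1$.

Next, let $u(z)=v(z^N)$. Suppose that on the circle $|w|=r^N$ we have $\max v=X$ and $|\partial v/\partial\arg w|\le X'$. Then $v\ge X-1$ on an arc of normalized length $1/(\pi(1+X'))$. The circular means of $e^u$ increase, so
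$$\log\int e^ud\mu\ge X-\log(1+X')-\Theta(r). \tag{6}$$

Write $|z|=e^{-s}$, $T(s)=\Theta(e^{-s})$ and $\Lambda=\log T$. The function $g(x)=\Lambda(e^{-x})$ is positive, non-decreasing and lower semicontinuous on $\mathbb R$. Let
$$\rho=\liminf_{x\to\infty}g(x)/x.$$
If $\beta>\rho$, then points $y_n$ minimizing $g(x)-\beta x$ on $(-\infty,n]$ exist and tend to infinity. We use them to produce Pólya peaks.

The following three cases cover every $\mu$.

### 3.2. The case $\limsup_{s\to0}\Lambda(s/2)/\Lambda(s)>1$

Choose $\eta>0$ and $s_n\to0$ with $\Lambda(s_n/2)\ge e^{3\eta}\Lambda(s_n)$. Put $N=\lfloor\eta/s_n\rfloor$ and
$$u_n=e^5\operatorname{Re}\big(e^{az^N}-1\big),\qquad0\le a\le e^{2\eta}\Lambda(s_n).$$
With $Y(r)=\exp(5+ar^N)$, inequality (6) holds with $X=Y-e^5$ and $X'=Y\log Y$.

For $a=0$ we have $\int e^{u_n}d\mu=1$. For the largest $a$ we have $Y(e^{-s_n})\ge T(s_n)^{e^\eta}$, so the integral tends to infinity. Choose $a=a_n$ so that it equals $1+\varepsilon$. Then (6) gives
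$$Y\le\Theta+C\log\Theta\quad\text{on }[0,1). \tag{7}$$

Thus $a_nr^N$ is bounded for each $r<1$. It therefore tends to zero for each $r<1$, which proves (B1). Also
$$u_n\le e^5T(s_n)^{e^{2\eta}}\le\tfrac12T(s_n/2),$$
so (5) holds with $\delta=\eta/4$.

For (B4) we use the inequality
$$-\operatorname{Re}e^w\le\exp\Big(L-\frac{\kappa}{L+1}\Big),\qquad L=|w|.$$
To check it, write $w=x+iy$, so that $x\le L-y^2/(2L)$. The cases $|y|\le\pi/2$ and $|y|\ge\pi$ are immediate. In the remaining case use $-\cos y\le e^{-(\pi-|y|)^2/2}$ and $y^2/L+(\pi-|y|)^2\ge\pi^2/(L+1)$.

It follows that $-u_n\le e^5+Y\exp(-\kappa/(\log Y-4))$. The right side increases with $Y$, so (7) yields, uniformly in $n$,
$$-u_n\le\Theta\Big(1-\frac\kappa{\log\Theta}-\frac{4\kappa-\kappa^2/2+o(1)}{\log^2\Theta}\Big),\qquad|z|\to1.$$
Since $4\kappa-\kappa^2/2>7$, (B4) follows.

### 3.3. The case $\Lambda(s/2)/\Lambda(s)\to1$ and $\rho\ge1$

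If $\rho=\infty$, put $d=n$ and let $x_n$ minimize $g(x)-nx$ on $\mathbb R$. If $\rho<\infty$, put $d=\lfloor\rho\rfloor$, take $y_n$ as above with $\beta=2d$, and let $x_n$ minimize $g(x)-\frac d2x$ on $[y_n,\infty)$. In both cases $s_n=e^{-x_n}\to0$. With $T_n=T(s_n)$, the minimality gives
$$T(s)\ge T_n\min\{(s_n/s)^{1/2},(s_n/s)^2\}^d,\qquad s>0. \tag{8}$$
Taking $s=s_n/2$ shows that $d=o(\log T_n)$.

Put $N=\lfloor1/s_n\rfloor$, $h(w)=4w(1+w)$, and
$$u_n=aT_n\operatorname{Re}\big(h(z^N)^d\big),\qquad0\le a\le1.$$
Now (6) holds with $X=aT_nh(r^N)^d$ and $X'=2dX$. For $a=1$ and $r=e^{-s_n}$ we have $X\ge2T_n$, because $h(1/e)>2$. So we can again choose $a$ with $\int e^{u_n}d\mu=1+\varepsilon$.

With $y=s/s_n$, (8) gives
$$|u_n(z)|\le T(s)\big(8e^{-y/2}\max\{y^{1/2},y^2\}\big)^d.$$
This proves (B1). It also gives an absolute $\delta>0$ such that $|u_n|\le\Theta/2$ outside the annulus $\delta<y<1/\delta$. In particular, (5) holds with $\delta/2$ in place of $\delta$.

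It remains to bound $u_n$ from below in this annulus. There $\log\Theta\sim\log T_n$ uniformly, so $d=o(\log\Theta)$. Hence (6) gives $X\le\Theta+C\log\Theta$.

Write $w=z^N=te^{i\alpha}$ with $|\alpha|\le\pi$. Then $t\ge e^{-1/\delta}$ and $|\arg h(w)|\le2|\alpha|$. So $u_n(z)<0$ forces $|\alpha|>\pi/(4d)$, and then
$$|1+w|^2\le(1+t)^2\Big(1-\frac t{16d^2}\Big).$$
For large $n$ we obtain
$$-u_n\le Xe^{-t/(32d)}\le\Theta\,(1-10/\log\Theta)$$
in the annulus. This proves (B4).

### 3.4. The case $\rho<1$

Here the blocks come from an equilibrium problem. We need a weak maximum principle.

**Lemma 6.** *Let $\phi\ge0$ be bounded and vanish a.e. on the arc $\{e^{i\alpha}:a<\alpha<b\}$. For $0\le t<1$ put*
$$H(\alpha)=\int P(t\zeta,e^{i\alpha})\,e^{P[\phi](t\zeta)}\,dm(\zeta).$$
*Then $H\le C_1(H(a)+H(b))$ on $(a,b)$, where $C_1$ is an absolute constant.*

*Proof.* The case $t\le1/2$ is trivial. Let $t>1/2$, $h=1-t$ and $p(\alpha)=P(t,e^{i\alpha})$. The inequality $p''\ge0$ is equivalent to
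$$4t\sin^2\alpha\ge\big(h^2+2t(1-\cos\alpha)\big)\cos\alpha.$$
It holds on $[2h,2\pi-2h]$: when $\cos\alpha>0$, the right side is at most $h^2+t\sin^2\alpha$, and $|\sin\alpha|\ge4h/\pi$. Hence $\psi(\alpha)=\exp P[\phi](te^{i\alpha})$ is convex on $[a+2h,b-2h]$.

Let $J=[a+3h,b-3h]$, which may be empty. For $\alpha\in J$ and $2h\le x\le3h$, convexity gives $\psi(\alpha)\le\psi(a+x)+\psi(b-x)$. Average over $x$ and use $p\asymp1/h$ on $[-3h,3h]$. This gives $\psi\lesssim H(a)+H(b)$ on $J$.

For $\alpha\notin J\pmod{2\pi}$ and $\alpha_0\in(a,b)$ we have
$$p(\alpha-\alpha_0)\lesssim p(\alpha-a)+p(\alpha-b).$$
Outside the arc, this holds because $p$ decreases with circular distance. Within $3h$ of an endpoint, it holds because $p\le2/h$. Splitting the integral $H(\alpha_0)$ over $J$ and its complement finishes the proof. ∎

Fix $\beta\in(\rho,1)$, and put $s_n=e^{-y_n}$ and $T_n=T(s_n)$. Then
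$$T(s)\ge T_n\min\{1,(s_n/s)^\beta\},\qquad s>0.$$
Fix $\delta>0$ with $288\,\delta^{1-\beta}\le1/2$. Put $N=\lfloor\delta/s_n\rfloor$, $I=\{e^{i\alpha}:|\alpha|\le\delta\}$, and
$$\mathcal K=\Big\{\phi:\ 0\le\phi\le\frac2{m(I)}1_I,\ \int\phi\,dm=1\Big\}.$$
For $b\ge0$ define
$$J_n(b)=\min_{\phi\in\mathcal K}\int\exp\big(b(P[\phi](z^N)-1)\big)\,d\mu.$$
The set $\mathcal K$ is weak\* compact, and the integral is jointly continuous in $(b,\phi)$. So the minimum exists, $J_n$ is continuous, and $J_n(0)=1$.

If $|z|=e^{-s_n}$ and $z^N/|z|^N\in I$, then $P[\phi](z^N)\ge1/(18\delta)$ for all $\phi\in\mathcal K$. Hence $J_n(72\delta T_n)\ge m(I)e^{T_n}\to\infty$. Choose $0<b\le72\delta T_n$ with $J_n(b)=1+\varepsilon$. Let $\phi$ be a minimizer, and put $u_n=b(P[\phi](z^N)-1)$.

By Harnack's inequality and the choice of $s_n$,
$$-2b|z|^N\le u_n\le\frac{2b|z|^N}{1-|z|^N},\qquad2b|z|^N\le\tfrac12\max\{1,Ns\}\,e^{-Ns}\,T(s).$$
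These bounds give (B1) and $u_n\ge-\Theta/2$, hence (B4).

We turn to (B3). The first variation shows that $\phi$ minimizes the linear functional $\phi'\mapsto\int G_n\phi'\,dm$ on $\mathcal K$. Let $E$ be the support of $\phi\,dm$. Let $I'=\{\xi\in I:\phi(\xi)<2/m(I)\}$, so that $m(I')\ge m(I)/2$. Then
$$G_n\ge\max_EG_n\quad\text{a.e. on }I',$$
since otherwise moving a little mass of $\phi$ into $I'$ would lower the functional.

By (4), $G_n\ge1-o(1)$ everywhere. Also $\int G_n\,dm=1+\varepsilon$. Therefore
$$\max_EG_n\le1+2\varepsilon/m(I)+o(1).$$
Let $G_n^r$ be the part of $G_n$ coming from $|z|\ge r$. Applying Lemma 6 to $b\phi$ on each circle gives $G_n^r\le2C_1\max_EG_n^r$ on $\mathbb T$, where we take $C_1\ge1$. By (4),
$$G_n\le1+2C_1\big(2\varepsilon/m(I)+\hat\mu(r)\big)+o(1).$$
Letting $r\to1$ proves (B3).

Finally, replace the bounded function $u_n(z)$ by $u_n(t_nz)$, with $t_n<1$ close enough to $1$. It then belongs to $\mathcal H$, and (B1)–(B4) persist. This completes the proof of Proposition 5. ∎

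## 4. The inductive step

Put
$$\gamma=\frac1{2C_0},\qquad\iota(U)=\inf_{\mathbb D}(U+k),\qquad M_p(q,r)=\int|q(r\zeta)|^p\,dm(\zeta).$$
Weak\* convergence of measures is taken on $\overline{\mathbb D}$.

**Lemma 7.** *Let $U\in\mathcal H$, and let $E\in C(\mathbb T)$ be strictly positive. There are $V_n\in\mathcal H$ such that:*

1. *$V_n\to U$ locally uniformly, and $\liminf\iota(V_n)\ge\iota(U)$;*
2. *$\mathcal Be^{V_n}\le\mathcal Be^U+E+o(1)$;*
3. *$e^{V_n}\mu$ converges weak\* to a measure that is at least $e^U\mu+\gamma Em$.*

*Proof.* Choose $\varepsilon>0$ so small that $\phi=\log(E/(C_0\varepsilon))-U\ge0$ on $\mathbb T$. Choose $\chi\in C(\mathbb T)$ with mean zero, $\chi\le1$, and $\chi=1$ on a half circle. Put
$$U_j=U+P[\phi(\zeta)\chi(\zeta^j)].$$
Then $U_j\to U$ boundedly and locally uniformly. Hence $\mathcal Be^{U_j}\to\mathcal Be^U$ uniformly. Since $k\to\infty$ at the boundary, also $\liminf\iota(U_j)\ge\iota(U)$.

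On $\mathbb T$ we have $C_0\varepsilon e^{U_j}\le E$, with equality where $\chi(\zeta^j)=1$. So every weak\* limit of $\varepsilon e^{U_j}m$ is at least $\gamma Em$.

Now fix $j$, put $\psi=e^{U_j}$, and take $u_n$ from Proposition 5. By (B1) and (B4), $\liminf_n\iota(U_j+u_n)\ge\iota(U_j)$. Every weak\* limit of $e^{u_n}\mu$ is rotation invariant, equals $\mu$ on $\mathbb D$, and has mass $1+\varepsilon$. Thus
$$\psi e^{u_n}\mu\to\psi\,(\mu+\varepsilon m).$$

Moreover,
$$\mathcal B(\psi e^{u_n})(\zeta)-\mathcal B\psi(\zeta)=\psi(\zeta)\big(\mathcal Be^{u_n}(\zeta)-1\big)+\int P(z,\zeta)\big(\psi(z)-\psi(\zeta)\big)(e^{u_n}-1)\,d\mu.$$
The last integral tends to zero uniformly. Its part over $|z-\zeta|<\eta$ is small for small $\eta$, by (B3) and uniform continuity. The rest is $O\big(\eta^{-2}\int(1-|z|)|e^{u_n}-1|\,d\mu\big)=o(1)$. Hence
$$\mathcal Be^{U_j+u_n}\le\mathcal Be^{U_j}+E+o(1).$$
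A diagonal sequence $U_j+u_{n(j)}$, passed to a subsequence, has the required properties. ∎

The next lemma handles all exponents at once, including $p<1$. Put
$$\ell=\lceil p/2\rceil,\qquad\lambda_p=2\ell/p\ge1,\qquad\theta_p=1-\frac{\gamma}{10\lambda_p}.$$

**Lemma 8.** *Let $\sigma_n$ be positive measures on $\mathbb D$ with $\mathcal B\sigma_n\le2$, converging weak\* to a measure that is at least $\gamma m$. Fix $r<1$. Then for all large $n$, simultaneously for all $p>0$ and all polynomials $q$,*
$$M_p(q,r)\le\int|q|^pd\sigma_n+\theta_pM_p(q,1).$$

*Proof.* Let $G\in H^2$ have norm $1$. Put $G_r(z)=G(rz)$ and $\Delta=1-M_2(G,r)$. By subharmonicity and Parseval's identity,
$$\int|G-G_r|^2d\sigma_n\le2\|G-G_r\|_{H^2}^2\le2\Delta.$$
The functions $|G_r|^2$ form a precompact set in $C(\overline{\mathbb D})$. So for large $n$, independently of $G$,
$$\gamma(1-\Delta)-\frac\gamma2\le\int|G_r|^2d\sigma_n\le2\int|G|^2d\sigma_n+4\Delta.$$
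By homogeneity, every $G\in H^2$ satisfies
$$\frac\gamma{10}M_2(G,1)\le\int|G|^2d\sigma_n+M_2(G,1)-M_2(G,r). \tag{9}$$

Let $B$ be the Blaschke factor of $q\ne0$. Put $\varphi=(q/B)^{p/2}$ and $G=B^\ell\varphi$. Then $|G|^2\le|q|^p$, with equality on $\mathbb T$. Since $1-x^{\lambda_p}\le\lambda_p(1-x)$ on $[0,1]$, we also have
$$|\varphi|^2-|G|^2\le\lambda_p\big(|\varphi|^2-|q|^p\big).$$
Together with $M_2(\varphi,r)\le M_2(\varphi,1)$, this gives
$$M_2(G,1)-M_2(G,r)\le\lambda_p\big(M_p(q,1)-M_p(q,r)\big).$$
Insert this in (9) and divide by $\lambda_p$. ∎

**Lemma 9.** *Let $j\ge1$, $0<r<1$ and $\eta>0$. Let $U\in\mathcal H$ satisfy $1-\mathcal Be^U\ge1/(2j)$. Then there are $V\in\mathcal H$ and $R\in(r,1)$ such that:*

*(a) $|V-U|<\eta$ on $|z|\le r$, and $\iota(V)>\iota(U)-\eta$;*

*(b) $1-\mathcal Be^V\ge1/(2(j+1))$;*

*(c) $1-\int_{|z|<R}e^Vd\mu\le\big(1-\frac\gamma{5(j+1)}\big)\big(1-\int e^Ud\mu\big)$;*

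*(d) for all $p>0$ and all polynomials $q$,*
$$M_p(q,r)\le16j^2\int_{r<|z|<R}|q|^pe^Vd\mu+\theta_pM_p(q,R).$$

*Proof.* Put $D=1-\mathcal Be^U$ and $t=1/(j+1)$. Lemma 7 with $E=tD/4$ gives a function $U'$ that satisfies (a) with $\eta/2$, and
$$\mathcal Be^{U'}\le\mathcal Be^U+\frac{tD}2,\qquad\int e^{U'}d\mu\ge\int e^Ud\mu+\frac{\gamma t}5\int D\,dm.$$

Apply Lemma 7 again, to $U'$ and the constant $E_0=1/(16j^2)\le tD/4$. For large $n$ the resulting $V_n$ satisfies (a). It satisfies (b) because $1-\mathcal Be^{V_n}\ge(1-t)D$. Also $\int e^{V_n}d\mu>\int e^{U'}d\mu$, so (c) holds for all $R$ close enough to $1$.

For (d), fix $r'\in(r,1)$ with $\hat\mu(r')\max e^{U'}<E_0/2$. The measures
$$E_0^{-1}e^{V_n}1_{\{|z|>r'\}}\,\mu$$
have balayage at most $3/2+o(1)$, and their weak\* limit is at least $\gamma m$. Restrict the $n$-th measure to a compact disc carrying all but $1/n$ of its mass. Let $\sigma_n$ be the image of this restriction under $z\mapsto z/R_n$.

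Choose $R_n\in(\sqrt r,1)$ tending to $1$ so fast that $\sigma_n$ is compactly supported in $\mathbb D$, $\mathcal B\sigma_n\le2$, and (c) holds. The weak\* limit is unchanged. Lemma 8, applied with the radius $\sqrt r$ to $q(R_nz)$, gives (d) for $V=V_n$ and $R=R_n$ when $n$ is large. ∎

## 5. Proof of Theorem 1

**Construction.** Start with the constants $U_l=-l$ for $l\ge1$. They satisfy $1-\mathcal Be^{U_l}\ge1/2$. Run through the pairs $(i,j)$ with $1\le i\le j$, ordered first by $j$ and then by $i$.

Suppose $(i,j)$ is the $\nu$-th pair. Choose $r_{ij}\in(1-1/\nu,1)$ larger than all earlier radii, and such that the current functions satisfy
$$\hat\mu(r_{ij})\max e^{U_l}\le2^{-j-l}\qquad\text{for all }l.$$
This is possible because only finitely many $U_l$ have been changed. Apply Lemma 9 to $U_i$ with this $j$, $r=r_{ij}$ and $\eta=2^{-\nu}$. Replace $U_i$ by $V$, and put $A_{ij}=\{r_{ij}<|z|<R\}$. Part (b) of the lemma allows the process to continue.

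All later steps together change each $U_l$ by at most $2^{-\nu}$ on $|z|\le R$. So each $U_i$ converges locally uniformly to a harmonic function. We write this limit as $\log|F_i|$, with $F_i$ holomorphic and zero-free.

**Parts (a) and (b).** Lemma 9(a) gives part (b) of the theorem. Fatou's lemma gives $\mathcal B|F_i|\le1$. Since $\prod_j\big(1-\frac\gamma{5(j+1)}\big)=0$, Lemma 9(c) gives $\int|F_i|\,d\mu\ge1$. Hence $\mathcal B|F_i|=1$ a.e., which is part (a).

**Part (c).** Fix $p$ and put $f_i=F_i^{1/p}$. For every polynomial $q$, the construction gives
$$M_p(q,r_{ij})\le16e\,j^2\int_{A_{ij}}|qf_i|^pd\mu+\theta_pM_p(q,r_{i,j+1}), \tag{10}$$
$$\int_{A_{ij}}|qf_l|^pd\mu\le e\,2^{-j-l}M_p(q,r_{l,j+l})\qquad(l\ne i). \tag{11}$$

Let $Q=\sum q_lf_l$ be a finite sum with polynomial coefficients. Since $\sum l^{-2}<2$,
$$|q_if_i|^p\le3^p\Big(|Q|^p+\sum_{l\ne i}l^{2p}|q_lf_l|^p\Big).$$
For an integer $J$ to be chosen, define the finite number
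$$\Sigma=\sup\big\{j^{-2}M_p(q_i,r_{ij}):\ i\ge1,\ j\ge\max(i,J)\big\}.$$
For $j\ge\max(i,J)$, (10) and (11) give
$$j^{-2}M_p(q_i,r_{ij})\le C_p\|Q\|^p+\Big(C_p\sum_ll^{2p}(j+l)^22^{-j-l}+\theta_p\big(1+\tfrac1j\big)^2\Big)\Sigma.$$
Choose $J$, independently of $Q$, so that the bracket is at most $(1+\theta_p)/2$ for $j\ge J$. Then $\Sigma\le C\|Q\|^p$, and hence
$$|q_i(0)|^p\le C(i+J)^2\|Q\|^p.$$

So $Q\mapsto q_i(0)$ extends to a continuous linear functional $L_i$ on the invariant subspace generated by all the $f_l$. It satisfies $L_i(f_l)=\delta_{il}$ and $L_i(zQ)=0$. For $l\ne i$, the functional $L_l$ vanishes on $[f_i]$ but not at $f_l$. Thus $f_i$ is not cyclic.

Let $\mathcal M$ be generated by $n$ of the $f_i$. The functionals show that these generators are linearly independent modulo $z\mathcal M$, so the index is at least $n$. The shift is bounded below on $A^p(\mu)$. Hence, for finite $n$, the sum of $z\mathcal M$ and the span of the generators is closed. It is also dense in $\mathcal M$, so the index is exactly $n$. ∎

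## 6. Sharpness: proof of Theorem 2(b)

With $|z|=e^{-s}$, take
$$\lambda(s)=e^{1/s},\qquad W(s)=e^{\lambda(s)},\qquad\omega=e^{-W}.$$
This weight satisfies (1). Put $a=-\lambda'=\lambda/s^2$ and $h=s^2/\sqrt\lambda$, so that $ah=\sqrt\lambda$. All estimates below are for small $s$.

Replacing $s$ by $s+x$ with $|x|\le h$ changes $\lambda$, $a$ and $h$ by factors $1+o(1)$. Since $\lambda''\sim h^{-2}$, Taylor's formula gives
$$e^{ax}W(s+x)=W(s)\exp\Big((1+o(1))\frac{x^2}{2h^2}\Big),\qquad|x|\le h. \tag{12}$$

Let $1/F\in A^1(\omega_c)$, and fix $c_1$ with $\kappa<c_1<c$. Write
$$g(\zeta)=\log F(e^{-\zeta})=\sum b_ne^{-n\zeta},\qquad u=\operatorname{Re}g,\qquad s=\operatorname{Re}\zeta.$$
On discs of radius $W^{-2}$, the functions $W$ and $W/\lambda$ vary by $O(1)$. The sub-mean inequality for $|1/F|$ on these discs gives
$$-u\le W-cW/\lambda+4\lambda+O(1)\le W(1-c_1/\lambda). \tag{13}$$

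**Step 1: an upper bound for $u$.** Carathéodory's inequality gives $|b_n|e^{-ns}\le CW(s)$. Use this at $s\pm h$, together with (12), to get
$$|b_n|e^{-ns}\le CWe^{-|n-a|h}.$$
Summing gives $|g|\le CW/h$.

Fix $\zeta$ and put $G(\xi)=e^{a\xi}g(\zeta+\xi)$. By (12), $|G|\le CW/h$ for $|\xi|\le h$. Therefore the mean of $G$ over the four points $\xi=(\pm1\pm i)\pi/a$ equals
$$G(0)+O\big(Wh^{-1}(ah)^{-4}\big)=g(\zeta)+o(W/\lambda).$$
At these points $e^{a\xi}=-e^{ax}$, where $x=\pm\pi/a$, and $x^2/(2h^2)=\kappa/\lambda$. So (12) and (13) give
$$\operatorname{Re}G(\xi)\le W\Big(1+\frac{\kappa-c_1+o(1)}\lambda\Big).$$
Combining this with (13), we find $\varepsilon>0$ such that
$$|u|\le W(1-\varepsilon/\lambda). \tag{14}$$
In particular, $F\in A^1(\omega)$.

**Step 2: dilations.** The gradient estimate on discs of radius $1/a$ now gives $|g'|\le CaW=C|W'|$. Integrating horizontally, we get $|g|\le CW$. Thus $|G|\le CW$ for $|\xi|\le h$. By Schwarz's lemma there is a fixed $c_2\in(0,1)$ such that $|G(x)-G(0)|\le W$ for $0\le x\le c_2h$. For these $x$,
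$$u(\zeta)-u(\zeta+x)\le(1-e^{-ax})u(\zeta)+e^{-ax}W\le W.$$

For $x\ge c_2h$, (12) and (14) give
$$|u(\zeta+x)|\le W(s+c_2h)+C\le CWe^{-c_2\sqrt\lambda}+C=o(W/\lambda).$$
By (14), again $u(\zeta)-u(\zeta+x)\le W$.

Consequently $|F(z)/F(rz)|\,\omega(z)\le C$ for all $z\in\mathbb D$ and $0<r<1$. Put $f=F^{1/p}$. By dominated convergence, $f(z)/f(rz)\to1$ in $A^p(\omega)$ as $r\to1$. These quotients lie in $[f]$, and the polynomials are dense. So $f$ is cyclic. ∎

## 7. Proof of Theorem 4

We follow the resolvent reduction of [BHV, §4], replacing its Hilbert–Schmidt estimate by a Schur test. Put $F=F_1$, $\mathcal M=[f]$, and
$$\psi_w(z)=\frac{1-f(z)/f(w)}{z-w},\qquad w\in\mathbb D.$$
We claim that
$$\int|\langle\psi_w,g\rangle|^2d\mu(w)\le C\|g\|^2,\qquad g\in A^2(\mu). \tag{15}$$

Write $K=K(|w|)$. From $M_1(F,r)\le1/\hat\mu(r)$ with $r=(1+|w|)/2$, and from Theorem 1(b), we get
$$\big|\log|F(z)|\big|\le CK\qquad\text{for }|z-w|\le(1-|w|)/4.$$
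The gradient estimate then gives $|\psi_w(z)|\le CK/(1-|w|)$ when $|z-w|\le(1-|w|)/(8K)$. For all other $z$ we have $|1-\bar wz|\le17K|z-w|$. In both cases,
$$|\psi_w(z)|\le CKe^{k(w)/2}\,\frac{1+|f(z)|}{|1-\bar wz|}.$$

By subharmonicity and Theorem 1(a),
$$\int\frac{1+|F(z)|}{|1-\bar wz|}\,d\mu(z)\le2\int_{\mathbb T}\frac{dm(\zeta)}{|1-\bar w\zeta|}\le CK.$$
The Cauchy–Schwarz inequality therefore gives
$$|\langle\psi_w,g\rangle|^2\le CK^3e^{k(w)}\int\frac{|g(z)|^2}{|1-\bar wz|}\,d\mu(z).$$
Integrating first over circles in $w$ bounds the left side of (15) by $C\|g\|^2\int K^4e^k\,d\mu$. This integral is finite by (2) and (3), because $4<\kappa$. This proves (15).

Let $\Pi$ be the orthogonal projection of $A^2(\mu)$ onto $\mathcal M^\perp$, and let $\mathbf T$ be the compression of the shift to $\mathcal M^\perp$. Since $f$ is zero-free, $\mathbf T-w$ is invertible for $w\in\mathbb D$, with
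$$(\mathbf T-w)^{-1}\Pi g=\Pi\,\frac{g-g(w)f/f(w)}{z-w}.$$
Thus $\Pi\psi_w=\sum_{n\ge0}w^n\mathbf T^{-n-1}\Pi1$. For $g\in\mathcal M^\perp$, (15) becomes
$$\sum_{n\ge0}|\langle\mathbf T^{-n-1}\Pi1,g\rangle|^2\,\Omega(n)\le C\|g\|^2.$$
Hence $\mathbf Rz^n=\mathbf T^n\Pi1$, $n\in\mathbb Z$, defines a bounded operator $\mathbf R:\mathfrak L\to\mathcal M^\perp$. It extends $\Pi$ and satisfies $\mathbf R(zx)=\mathbf T\mathbf Rx$.

The kernel of $\mathbf R$ contains $f$ and is invariant under both shifts, so it contains $\mathcal N$. This gives $\mathcal N\cap A^2(\mu)=\mathcal M$.

For $n\ge0$, the functions $z^n-\mathbf Rz^n$ and $1-z^n\mathbf Rz^{-n}$ lie in $A^2(\mu)\cap\ker\mathbf R=\mathcal M$. So $x-\mathbf Rx\in\mathcal N$ for every Laurent polynomial $x$, and by continuity for every $x\in\mathfrak L$. Therefore $\mathcal N+A^2(\mu)=\mathfrak L$. ∎
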